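\documentclass[12pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bir}{\mathsf{b}}
\newcommand{\dea}{\mathsf{d}}
\newcommand{\row}{\mathsf{r}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Til}{\operatorname{Til}}

\title{Equivariant Schubert Calculus for\\ Vexillary Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Graham-positive Littlewood--Richardson rule for the product of two double Schubert polynomials indexed by arbitrary vexillary ($2143$-avoiding) permutations. There is no condition on their descents, nor on the permutation indexing the coefficient. The rule is a sum over tilings, and it stays positive when the two factors and the basis carry three different sets of equivariant variables. We also obtain a Graham-positive rule for a vexillary permutation times a $321$-avoiding permutation. The proofs use an integrable lattice model of type $D$.
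\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Double Schubert polynomials represent the Schubert classes in the equivariant cohomology of flag varieties. Consider the expansion
\begin{equation}\label{eq:product}
\Sch_u(x;y)\cdot\Sch_v(x;z)=\sum_{w\in S_\infty}c_{u,v}^w(t;y,z)\cdot\Sch_w(x;t).
\end{equation}
The equivariant Schubert structure constants are $c_{u,v}^w(t)=c_{u,v}^w(t;t,t)$. By Graham \cite{Gr}, they are nonnegative integer combinations of products of the positive roots $t_k-t_l$, $k>l$. Finding a combinatorial formula which shows this is a long-standing problem, open even for the integers $c_{u,v}^w(0)$. Positive rules are known in cases such as the following.
\begin{itemize}
\item One factor is very special: it is of Pieri type \cite{So,Ro}, or dominant \cite{Sa}, or (non-equivariantly) a two-row Schur polynomial \cite{Yu}.
\item The permutations $u,v$ have at most two descents between them \cite{MS,KT,Bu}, or (non-equivariantly) at most three \cite{KZ1}.
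\item The descents of $u,v$ are separated \cite{Hu,KZ3,FGX}, or (non-equivariantly) almost separated \cite{KZ3}.
\item Both $u$ and $v$ are inverse Grassmannian. This is due to Pechenik and Weigandt \cite{PW}, building on Wyser \cite{Wy}, and equivariantly to Chen, Fan, Xiong and Yao \cite{CFXY}.
\end{itemize}
We solve the problem under the assumption that
\begin{equation}\label{eq:assume}
\text{$u$ and $v$ are both vexillary, that is, they avoid the pattern $2143$.}
\end{equation}
The Schubert polynomials of vexillary permutations are flagged Schur polynomials \cite{LS,Wa}. Grassmannian, inverse Grassmannian and dominant permutations are all vexillary. Up to a polynomial factor, $S_n$ has $9^n$ vexillary permutations (see \cite{Ma}), against $2^n-n$ inverse Grassmannian ones. The descents of two vexillary permutations can be arbitrarily many and interleaved.

\subsection{Two subspaces and a flag}
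The method of \cite{Wy,PW,CFXY} rests on the fact that two subspaces and a complete flag have finitely many relative positions, classified by a quiver of type $D$ \cite{MWZ}. An inverse Grassmannian Schubert condition refers to only one fixed subspace, so two such conditions fit into this setting.

A vexillary Schubert condition on a flag $X_\bullet$ needs a whole auxiliary flag. Following Kempf and Laksov \cite{KL}, one chooses $K_1\subset\cdots\subset K_r$ with $\dim K_i=i$, such that $K_i$ lies in $X_{p_i}$ and in a fixed subspace of codimension $q_i$. Here $p_1\le\cdots\le p_r$ and $q_1\ge\cdots\ge q_r$. Two auxiliary flags together with a complete flag have infinitely many relative positions in general.

Our observation is that the auxiliary flags are never needed in full. We build both of them from the bottom up, and we integrate out each subspace as soon as it has been used. At any moment only a configuration
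\begin{equation}\label{eq:fork}
K^+,\,K^-\ \subseteq\ X_p\subseteq X_{p+1}\subseteq\cdots\subseteq X_n
\end{equation}
remains, and its diagram is again of type $D$. It evolves by adding a vector to $K^\pm$ and by requiring $K^\pm$ to lie in a hyperplane. This picture explains our definitions, but the proofs do not depend on it.

\subsection{A lattice model of type $D$}
We encode \eqref{eq:fork} by words whose letters index a basis of the vector representation of $\mathfrak{so}_{2n+2}$. Adding a vector becomes the action of a root vector. A hyperplane condition becomes a row of a lattice model, carrying one of the two half-spin representations. The Yang--Baxter equation turns the dependence on $w$ into divided differences, and at $w=e$ the leading term splits into two factors. The partition function has signs, but they disappear from its term of lowest degree, which is our rule.

The local rules owe much to Knutson and Zinn-Justin \cite{KZ3}. They introduced these representations into Schubert calculus to treat almost separated descents. Our ordinary tiles are pairs of their triangles, and our degree count extends their inversion charge. The marked tiles, the root vectors placed between the rows, and the boundary conditions are the new ingredients. Proving a product rule by a recursion in $w$ and one initial case is the strategy of \cite{FGX}.

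\subsection{Main results}
The statement uses the following notions.
\begin{itemize}
\item The program $P_u(y)$ of a vexillary permutation $u$.\hfill Definition \ref{def:vexprogram}
\item A schedule, which is a shuffle of two programs.\hfill Definition \ref{def:schedule}
\item The set $\Til(w)$ of tilings for a schedule, and their weights.\hfill Definition \ref{def:tiling}
\end{itemize}
A tiling is a sequence of words leading from $w^{-1}$ to a sorted word by explicit local moves. Its weight is a product of factors $t_k-y_l$ and $t_k-z_l$, one for each marked tile.

\subsection*{Main Theorem}
\emph{Let $u,v,w\in S_n$ with $u$ and $v$ vexillary. For any schedule of $P_u(y)$ and $P_v(z)$,
\begin{equation}\label{eq:main}
c_{u,v}^w(t;y,z)=\sum_{\mathcal T\in\Til(w)}\wt(\mathcal T).
\end{equation}
At $y=z=t$, each weight is either zero or a product of positive roots. If $\ell(w)=\ell(u)+\ell(v)$, then $c_{u,v}^w(0)$ is the number of tilings.}

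\begin{example}\label{eg:intro}
Take $u=w=1432$ and $v=1324$, and put $y=z=t$. The programs are
\[
P_u=\bir(2),\row(t_3),\bir(3),\row(t_2),\row(t_1),\qquad P_v=\bir(2),\row(t_2),\row(t_1).
\]
For the schedule below, exactly two tilings have nonzero weight. Each line shows the word produced by an instruction, and marked tiles are boxed.
\[
\begin{array}{l|cccc|cccc}
\text{start}&1&4&3&2&1&4&3&2\\\hline
\bir^+(2),\text{ color }2&1&4&3&+&1&4&3&+\\
\bir^-(2),\text{ color }1&1&4&3&\bar1&1&4&3&\bar1\\
\row^+(t_3)&1&4&3&\boxed{\bar1}&1&4&\bar1&3\\
\bir^+(3),\text{ color }3&1&4&+&\bar1&1&4&\bar1&+\\
\row^+(t_2)&1&+&\bar1&4&1&+&\boxed{\bar1}&4\\
\row^+(t_1)&+&+&-&4&+&+&-&4\\
\row^-(t_2)&+&\bar1&1&4&+&\bar1&1&4\\
\row^-(t_1)&\bar1&+&1&4&\bar1&+&1&4
\end{array}
\]
Thus $c_{u,v}^w(t)=(t_4-t_3)+(t_3-t_2)$, in agreement with the equivariant Monk rule.
\end{example}

\subsection{Applications}
Formula \eqref{eq:main} is a case of Theorem \ref{thm:general}, which expands the product of any two generating functions from a family of nonintersecting path models. That family also contains the double Schubert polynomials of $321$-avoiding permutations. This leads to a second rule, stated precisely in Theorem \ref{thm:mixed}.

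\subsection*{Theorem}
\emph{If $u$ is vexillary and $v$ is $321$-avoiding, then $c_{u,v}^w(t)$ is an explicit sum, over tilings, of products of positive roots.}

\medskip
For $u$ inverse Grassmannian, such a formula was asked for in \cite{CFXY}, where the non-equivariant case was solved. We also recover a rule for separated descents (Corollary \ref{cor:cycling}). Non-equivariantly, any two of $u,v,w_0w$ can serve as the special factors (Corollary \ref{cor:symmetry}). The problem for arbitrary $u,v$ remains open.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects the known facts that we use. Section \ref{sec:tilings} defines programs and tilings and states the general theorem. In Section \ref{sec:lattice} we construct the partition function and prove its recursion, and in Section \ref{sec:leading} we compute its term of lowest degree. Section \ref{sec:expansion} proves the theorems above. Appendix \ref{sec:YBE} verifies the Yang--Baxter equation.

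\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. For a statement $A$, the symbol $[A]$ is $1$ if $A$ holds and $0$ otherwise.

\subsection{Double Schubert polynomials}
We follow \cite{Ma}. Let $\partial_if=(f-s_if)/(x_i-x_{i+1})$, and let $\partial_w=\partial_{i_1}\cdots\partial_{i_\ell}$ for a reduced word $w=s_{i_1}\cdots s_{i_\ell}$. For the longest element $w_0\in S_n$ we have $\Sch_{w_0}(x;t)=\prod_{i+j\le n}(x_i-t_j)$. Moreover, $\partial_i\Sch_v=\Sch_{vs_i}$ if $v(i)>v(i+1)$, and $\partial_i\Sch_v=0$ otherwise. Since $\Sch_v(t;t)=[v=e]$, every $f\in\mathbb Z[x,y,z]$ satisfies
\begin{equation}\label{eq:extract}
f=\sum_{w\in S_\infty}(\partial_wf)|_{x=t}\cdot\Sch_w(x;t).
\end{equation}

We also use the pipe dream formula \cite{BB,FK}. The polynomial $\Sch_v(x;z)$ is the sum, over reduced pipe dreams of $v$, of the products of $x_k-z_l$ over the crosses $(k,l)$. Here the pipe entering row $k$ from the left leaves through the top of column $v(k)$.

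\subsection{Vexillary permutations}
Let $u$ be vexillary, with Rothe diagram $\{(i,j):j<u(i),\ i<u^{-1}(j)\}$. Let $\lambda=(\lambda_1,\dots,\lambda_r)$ be the partition formed by its nonzero row lengths, and let $\mu$ be the smallest Young diagram containing the Rothe diagram. Let $(p_i,q_i)$ be the southeasternmost box of $\mu$ on the diagonal through $(i,\lambda_i)$. These boxes lie in order along the rim of $\mu$, so
\begin{equation}\label{eq:pq}
p_1\le\cdots\le p_r,\qquad q_1\ge\cdots\ge q_r,\qquad q_i-p_i=\lambda_i-i.
\end{equation}

\begin{prop}[Knutson--Miller--Yong {\cite[Section 5]{KMY}}]\label{prop:KMY}
We have
\[
\Sch_u(x;y)=\sum_\tau\prod_{(i,j)\in\lambda}\bigl(x_{\tau(i,j)}-y_{\tau(i,j)+j-i}\bigr),
\]
where $\tau$ runs over the semistandard tableaux of shape $\lambda$ whose entries in row $i$ are at most $p_i$.
\end{prop}

\section{Programs and Tilings}\label{sec:tilings}

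\subsection{Programs}

\begin{definition}
A \emph{program} $P$ is a finite sequence of instructions of three kinds: \emph{births} $\bir(p)$ of \emph{level} $p\ge1$, \emph{deaths} $\dea$, and \emph{rows} $\row(y)$, where $y$ is one of the variables $y_l,z_l$. The levels must weakly increase. The \emph{population} $\rho$, which is the number of births so far minus the number of deaths so far, must never be negative.

A \emph{run} of $P$ moves particles on distinct positive integer sites, starting with no particles.
\begin{itemize}
\item At $\bir(p)$, a particle is created at site $p$, which must be vacant.
\item At $\dea$, the particle at site $1$ is removed; there must be one.
\item At $\row(y)$, each particle either stays at its site $k$, contributing a factor $x_k-y$, or moves to $k-1$, contributing $1$.
\end{itemize}
At the end, the occupied sites must be $1,\dots,\rho$. Let $\Phi_P(x)$ be the sum, over all runs, of the product of the factors.
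\end{definition}

A new particle is born to the right of all the others, and particles never pass each other. By following the sum of the occupied sites minus $\binom{\rho+1}2$, we see that $\Phi_P$ is homogeneous of degree
\begin{equation}\label{eq:deg}
\deg P:=\sum_{\text{rows}}\rho-\sum_{\text{births}}(p-\rho)-\sum_{\text{deaths}}\rho .
\end{equation}
Here and below, $\rho$ is taken just after the instruction in question.

\begin{definition}\label{def:vexprogram}
For a vexillary permutation $u$, the program $P_u(y)$ is as follows. For $l=q_1,q_1-1,\dots,1$, perform the births $\bir(p_i)$ with $q_i=l$, in increasing order of $i$, and then the row $\row(y_l)$. The program of the identity is empty.
\end{definition}

\begin{lemma}\label{lem:vex}
We have $\Phi_{P_u(y)}=\Sch_u(x;y)$.
\end{lemma}

\begin{proof}
The $i$-th particle goes from site $p_i$ to site $i$ during $q_i$ rows. By \eqref{eq:pq} it stays exactly $\lambda_i$ times, say in the rows $\row(y_l)$ with $l=l_{i1}<\cdots<l_{i\lambda_i}\le q_i$. Just before $\row(y_l)$, its site is $i+l-\#\{j:l_{ij}\le l\}$.

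Put $\tau(i,j)=i+l_{ij}-j$. The $j$-th stay contributes $x_{\tau(i,j)}-y_{\tau(i,j)+j-i}$. The inequalities on the $l_{ij}$ say that row $i$ of $\tau$ is weakly increasing, with entries between $i$ and $p_i$. Particle $i$ remains to the right of particle $i-1$ if and only if $l_{i-1,j}\le l_{ij}$ for all $j\le\lambda_i$, that is, $\tau(i-1,j)<\tau(i,j)$. Now apply Proposition \ref{prop:KMY}.
\end{proof}

Next, let $\alpha=(\alpha_1<\cdots<\alpha_h)$ and $\beta=(\beta_1<\cdots<\beta_h)$ satisfy $1\le\alpha_i\le\beta_i$. Let $v_{\alpha,\beta}$ be the permutation which sends $\alpha_i$ to $\beta_i$ and is increasing on the other positions. Every $321$-avoiding permutation $v$ has this form, with $\alpha=\{k:v(k)>k\}$ \cite{BJS}. Define the program $P_{\alpha,\beta}(z)$ as follows. First perform $\bir(\alpha_1),\dots,\bir(\alpha_h)$. Then, for $l=1,\dots,\beta_h$, perform a death if $l\in\beta$, followed in any case by $\row(z_l)$.

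The next lemma is a form of the flagged skew tableau formula of \cite{BJS,CYY}.

\begin{lemma}\label{lem:321}
We have $\Phi_{P_{\alpha,\beta}(z)}=\Sch_{v_{\alpha,\beta}}(x;z)$.
\end{lemma}

\begin{proof}
Let $v=v_{\alpha,\beta}$. Since $v(k)\le k$ for $k\notin\alpha$, every inversion $k<k'$ of $v$ has $k\in\alpha$ and $k'\notin\alpha$. So in a reduced pipe dream, the pipes $\alpha_i$ form the horizontal strands of all crosses and are never vertical strands. In each column $l<\beta_i$, pipe $\alpha_i$ therefore passes through a cross or climbs one row, and it enters column $\beta_i$ in row $1$. Recording the rows of these pipes gives a run of the same weight.

Conversely, given a run, put a cross at $(k,l)$ whenever a particle stays at $k$ in $\row(z_l)$. The pipes $\alpha_i$ then follow the particles, and the other pipes do not cross each other. So we obtain a pipe dream of $v$ with $\sum_i(\beta_i-\alpha_i)=\ell(v)$ crosses, which is thus reduced.
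\end{proof}

\subsection{Tilings}
Fix $n\ge1$. A \emph{word} is a sequence of $n$ letters from the alphabet
\[
\mathcal A=\{1,\dots,n\}\cup\{\bar1,\dots,\bar n\}\cup\{+,-\}.
\]
The letters $j$ and $\bar j$ have \emph{color} $j$; we call them \emph{plain} and \emph{barred}, respectively. For a sign $\eps$, the \emph{$\eps$-letters} are $\eps$ and all barred letters. A word is \emph{sorted} if it has the form
\[
\bar1\cdots\bar1\ \ \eps\cdots\eps\ \ j_1\cdots j_m,\qquad j_1\le\cdots\le j_m\ \text{ plain},
\]
where any of the three parts may be empty.

\begin{definition}\label{def:tile}
Fix a sign $\eps$. Letters act partially on subsets $D\subseteq[n]$ by
\[
\begin{aligned}
j\cdot D&=D\cup\{j\}&&\text{if $j$ exceeds all elements of $D$},&\qquad \eps\cdot D&=D&&\text{if }|D|=1,\\
\bar j\cdot D&=D\setminus\{j\}&&\text{if }j=\min D,&(-\eps)\cdot D&=D&&\text{if }D=\varnothing.
\end{aligned}
\]
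An \emph{$\eps$-tile} is a square with letters $a$ on the top and $b$ on the bottom, and subsets $D$ on the left and $D'$ on the right. There are two kinds.
\begin{itemize}
\item \emph{Ordinary tiles}: $a\cdot D$ and $b\cdot D'$ are both defined and are equal.
\item \emph{Marked tiles}: $a=b$ and $D=D'$. Moreover, either $a=\eps$ and $D=\varnothing$, or $a=\bar j$ with $j$ smaller than all elements of $D$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:schedule}
A \emph{schedule} of two programs $P^+,P^-$ is a shuffle of them in which the levels weakly increase. Each instruction keeps the sign of its program. The births are colored in order: a birth of level $p$ gets the largest color in $\{2,\dots,p\}$ not given to an earlier birth, and gets color $1$ if there is none.
\end{definition}

A schedule always exists, since the levels weakly increase in each program.

\begin{definition}\label{def:tiling}
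Fix a schedule whose levels are at most $n$, and let $w\in S_n$. A \emph{tiling} starts from the word $w^{-1}(1)\cdots w^{-1}(n)$, changes it at each instruction as follows, and must end at a sorted word.
\begin{itemize}
\item \emph{A birth of sign $\eps$ and color $j$.} Ignore the plain letters $c>j$ and the barred letters $\bar c$ with $c<j$. The rightmost remaining letter must be $j$ or $-\eps$. Replace it according to $j\mapsto\eps$ or $-\eps\mapsto\bar j$.
\item \emph{A death of sign $\eps$.} Ignore the plain letters $c>1$. The leftmost remaining letter must be $\eps$ or $\bar1$. Replace it according to $\eps\mapsto1$ or $\bar1\mapsto-\eps$.
\item \emph{A row $\row^\eps(y)$.} Place a row of $n$ $\eps$-tiles under the word, with matching labels and with $\varnothing$ at both ends. The bottom labels form the new word. A marked tile in column $k$ has weight $t_k-y$.
\end{itemize}
The weight $\wt(\mathcal T)$ of a tiling $\mathcal T$ is the product of the weights of its marked tiles. The set of tilings is denoted by $\Til(w)$.
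\end{definition}

For instance, in the first tiling of Example \ref{eg:intro}, the subsets in the row $\row^+(t_2)$ are $\varnothing,\varnothing,\{4\},\{1,4\},\varnothing$.

\begin{theorem}\label{thm:general}
Let $P^+,P^-$ be programs whose levels are at most $n$, and let $w\in S_n$. For any schedule, the coefficient of $\Sch_w(x;t)$ in $\Phi_{P^+}(x)\,\Phi_{P^-}(x)$ is $\sum_{\mathcal T\in\Til(w)}\wt(\mathcal T)$. Every tiling has exactly $\deg P^++\deg P^--\ell(w)$ marked tiles.
\end{theorem}

For the next two sections we fix a schedule and put $d=\deg P^++\deg P^-$.

\section{The Lattice Model}\label{sec:lattice}

\subsection{Row operators}
Let $V$ be the $\mathbb Q$-vector space with basis $\{e_a\}_{a\in\mathcal A}$. Give it the symmetric form whose nonzero values are
\[
(e_j,e_{\bar j})=1,\qquad(e_+,e_-)=-1,
\]
and let $\{e^a\}$ be the dual basis. Let $\gamma$ map $V$ into its Clifford algebra, with $\gamma(x)\gamma(x')+\gamma(x')\gamma(x)=(x,x')$. Write $\gamma_a=\gamma(e_a)$ and $\gamma^a=\gamma(e^a)$. For a Clifford module $\Lambda$, define an operator on $V\otimes\Lambda$ by
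\begin{equation}\label{eq:L}
L(\zeta)(e_a\otimes\psi)=\sum_b e_b\otimes\bigl(\gamma^b\gamma_a+\zeta\,\delta_{ab}\bigr)\psi .
\end{equation}
On $V\otimes V$, let $\Pi$ be the flip, let $Q(x\otimes x')=(x,x')\sum_ae_a\otimes e^a$, and put
\[
\check R(\zeta)=1+\zeta\,\Pi-\frac{\zeta}{\zeta+n}\,Q .
\]
The following form of the Yang--Baxter equation goes back to \cite{SW,ZZ}. It is proved in Appendix \ref{sec:YBE}.

\begin{prop}\label{prop:YBE}
On $V\otimes V\otimes\Lambda$, with $L_i$ acting on the $i$-th copy of $V$ and on $\Lambda$,
\[
\check R(\zeta_1-\zeta_2)\,L_2(\zeta_2)L_1(\zeta_1)=L_2(\zeta_1)L_1(\zeta_2)\,\check R(\zeta_1-\zeta_2).
\]
\end{prop}

For a sign $\eps$, let $\Lambda^\eps$ be the exterior algebra on $\psi_0,\psi_1,\dots,\psi_n$. With $\iota_c$ denoting contraction, it is a Clifford module by
\[
\gamma_j=\psi_j\wedge{},\qquad\gamma_{\bar j}=\iota_j,\qquad\gamma_{-\eps}=\psi_0\wedge{},\qquad\gamma_\eps=-\iota_0 .
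\]
For $T\subseteq\{0,\dots,n\}$, let $\psi_T$ be the product of the $\psi_c$ with $c\in T$. We take it in increasing order if $0\notin T$, and in decreasing order if $0\in T$. In this basis, $\gamma^b$ is the transpose of $\gamma_b$. A set $T$ of given parity is determined by $D=T\setminus\{0\}$.

\begin{lemma}\label{lem:sign}
Let $|T|$ be even and $D=T\setminus\{0\}$. If $a\cdot D$ is defined, then $\gamma_a\psi_T=\psi_{T^*}$, where $|T^*|$ is odd and $T^*\setminus\{0\}=a\cdot D$.
\end{lemma}

\begin{proof}
For $a=j$, the new factor $\psi_j$ belongs at the front or at the back of $\psi_T$, and $|T|$ is even. For $a=\bar j$, the factor $\psi_j$ is preceded by $0$ or by $|T|-2$ factors. Finally, $\gamma_{-\eps}1=\psi_0$ and $\gamma_\eps(\psi_c\wedge\psi_0)=\psi_c$.
\end{proof}

Define the \emph{row operator} $R^\eps(y)$ on $V^{\otimes n}$ to be the matrix coefficient of
\[
L_n(t_n-y)\cdots L_2(t_2-y)L_1(t_1-y)
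\]
from $\psi_\varnothing\in\Lambda^\eps$ to $\psi_\varnothing$.

\subsection{The partition function}
Consider the following elements of $\mathfrak{so}(V)$, which kill all basis vectors not shown:
\[
\begin{aligned}
F_j^\eps&:\ e_j\mapsto e_\eps,&& e_{-\eps}\mapsto e_{\bar j}&&(1\le j\le n),\\
E^\eps&:\ e_\eps\mapsto e_1,&& e_{\bar1}\mapsto e_{-\eps},\\
G_j&:\ e_j\mapsto e_1,&& e_{\bar1}\mapsto-e_{\bar j}&&(2\le j\le n).
\end{aligned}
\]
They act on $V^{\otimes n}$ by the Leibniz rule.

In the schedule, replace each $\bir^\eps(p)$ by $F_1^\eps$, each $\dea^\eps$ by $E^\eps$, and each $\row^\eps(y)$ by $R^\eps(y)$. Insert $G_2,\dots,G_n$ in this order, placing $G_j$ just before the first birth of level at least $j$, or at the end if there is no such birth. Let $M$ be the product of these operators, the first one acting first.

Put $W=\{1,\bar1,+,-\}$, and define $\xi\in V^*$ by $\xi(e_a)=[a\in W]$. The \emph{partition function} of $w\in S_n$ is the polynomial
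\[
Z_w=\xi^{\otimes n}\bigl(M(e_{w^{-1}(1)}\otimes\cdots\otimes e_{w^{-1}(n)})\bigr).
\]

\begin{prop}\label{prop:recursion}
We have $Z_{s_iw}=(s_i+\partial_i)Z_w$, where $s_i$ and $\partial_i$ act on the variables $t$.
\end{prop}

\begin{proof}
Put $\zeta=t_i-t_{i+1}$, and let $\check R_i$ be $\check R(\zeta)$ acting on the factors $i$ and $i+1$. It commutes with $\mathfrak{so}(V)$. So Proposition \ref{prop:YBE} gives $\check R_iM=(s_iM)\check R_i$.

Since $\sum_a\xi(e_a)\xi(e^a)=2-2=0$, we have $\xi^{\otimes n}\check R_i=(1+\zeta)\xi^{\otimes n}$. Also, $Q$ kills $e_j\otimes e_{j'}$ for plain letters $j,j'$. Therefore
\[
(1+\zeta)Z_w=s_iZ_w+\zeta\,s_iZ_{s_iw}.
\]
This says $s_iZ_{s_iw}=Z_w+\partial_iZ_w$. Now apply $s_i$.
\end{proof}

A \emph{coloring} assigns to each birth of level $p$ a color in $[p]$, with no color other than $1$ used twice. For a coloring $\mathbf c$, define $M_{\mathbf c}$ like $M$, but omit all $G_j$ and use $F_j^\eps$ for a birth of color $j$. Let $J(\mathbf c)\subseteq\{2,\dots,n\}$ be the set of unused colors.

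\begin{lemma}\label{lem:coloring}
We have $M=\sum_{\mathbf c}\bigl(\prod_{j\in J(\mathbf c)}G_j\bigr)M_{\mathbf c}$.
\end{lemma}

\begin{proof}
From the definitions, $F_1^\eps G_j=G_jF_1^\eps+F_j^\eps$, and $G_j$ commutes with $E^\eps$ and with $G_c$ and $F_c^\eps$ for $c\ge2$.

It also commutes with the row operators. Indeed, $\hat G=\gamma_1\gamma_{\bar j}$ satisfies $[\hat G,\gamma(x)]=\gamma(G_jx)$, so $L(\zeta)$ commutes with $G_j\otimes1+1\otimes\hat G$. Moreover, $\hat G$ and its transpose both kill $\psi_\varnothing$.

Now move each $G_j$ to the end. It either gets there, or it turns one of the births of level at least $j$ from $F_1^\eps$ into $F_j^\eps$.
\end{proof}

\section{The Leading Term}\label{sec:leading}

Expand a product of our operators as a sum over \emph{configurations}. A configuration records the word after each operator, and the column in which each element of $\mathfrak{so}(V)$ acts. For each row operator it also records the intermediate even sets $T_0=\varnothing,T_1,\dots,T_n=\varnothing$, and one of the two summands of \eqref{eq:L} in each column. We call a column \emph{marked} if the second summand is chosen, and we write $D_k=T_k\setminus\{0\}$.

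We keep only the configurations with nonzero contribution. Such a contribution is $\pm\prod(t_k-y)$, the product being over the marked columns of all rows. We now bound the number of these columns from below.

\subsection{The dimension of a word}
Attach to each letter a vector with coordinates $\kappa^+,\kappa^-,\chi_1,\dots,\chi_n$, where
\[
\kappa^\eps(a)=[a\text{ is an $\eps$-letter}],\qquad\chi_l(j)=[j\le l],\qquad\chi_l(\pm)=1,\qquad\chi_l(\bar j)=2-[j\le l].
\]
We identify letters with their vectors. Put $\chi_0=\kappa^++\kappa^-$; then the formulas for $\chi_l$ hold for $l=0$ too. Define a bilinear form by
\[
\langle a,b\rangle=\sum_{\eps=\pm}\kappa^\eps(a)\,(\chi_1-\kappa^\eps)(b)+\sum_{l=1}^{n-1}\chi_l(a)\,(\chi_{l+1}-\chi_l)(b).
\]
For any vector $a$, we have
\begin{equation}\label{eq:form}
\langle a,j\rangle=\chi_{j-1}(a),\qquad\langle a,\bar j\rangle=(\chi_0-\chi_{j-1})(a),\qquad\langle a,\eps\rangle=\kappa^{-\eps}(a).
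\end{equation}
The \emph{dimension} of a sequence $\ba$ of vectors is $\dim\ba=\sum_{k<k'}\langle a_{k'},a_k\rangle$. By \eqref{eq:form}, the word $w^{-1}$ has dimension $\ell(w)$.

\begin{lemma}\label{lem:sorted}
If all letters of a word $\ba$ are plain or belong to $W$, then $\dim\ba\ge0$, with equality if and only if $\ba$ is sorted.
\end{lemma}

\begin{proof}
By \eqref{eq:form}, all terms of $\dim\ba$ are nonnegative. We have $\langle a,\bar1\rangle=0$ always. We have $\langle a,\eps\rangle=0$ if and only if $a\notin\{-\eps,\bar1\}$. Finally, $\langle a,j\rangle=0$ if and only if $a$ is plain and $a\ge j$.
\end{proof}

In a row of sign $\eps$, we also regard each subset $D\subseteq[n]$ as a vector:
\[
\kappa^\eps(D)=-\lceil|D|/2\rceil,\qquad\kappa^{-\eps}(D)=-\lfloor|D|/2\rfloor,\qquad\chi_l(D)=-\#\{c\in D:c>l\}.
\]
To explain this, write $\theta_j=\frac12(j-\bar j)$ and $\theta_0=\frac12((-\eps)-\eps)$, as combinations of the vectors of letters. The vector of $D$ is $\sum_{c\in T}\theta_c$, where $T$ is the even set with $T\setminus\{0\}=D$. The pairs $\{j,\bar j\}$ and $\{+,-\}$ all have the same sum, so each letter is a fixed vector plus $\pm\theta_c$. The sign is $+$ or $-$ according as $\gamma_a$ creates or removes $\psi_c$. Hence, if a row takes $\ba$ to $\bb$, then
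\begin{equation}\label{eq:conserve}
D_{k-1}+a_k=b_k+D_k\qquad\text{as vectors}.
\end{equation}
Summing over the first $k$ columns, we obtain:
\begin{equation}\label{eq:prefix}
\parbox{0.82\linewidth}{among the first $k$ letters, the number of $\eps$-letters grows by $\lceil|D_k|/2\rceil$, and the number of $(-\eps)$-letters grows by $\lfloor|D_k|/2\rfloor$.}
\end{equation}
In particular, the total number of $\eps$-letters always equals the population of $P^\eps$.

\subsection{Charges}
In the next two lemmas, $\rho$ is the population of $P^\eps$ after the step.

\begin{lemma}\label{lem:row}
Suppose that a row of sign $\eps$ in a configuration takes $\ba$ to $\bb$ and has $m$ marked columns. Then
\[
\dim\bb=\dim\ba-\rho+m-\ch
\]
for an integer $\ch\ge0$. The rows with $\ch=0$ are exactly the rows of $\eps$-tiles, with marked columns corresponding to marked tiles. They contribute with the sign $+$.
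\end{lemma}

\begin{proof}
Consider the sequences $(b_1,\dots,b_k,D_k,a_{k+1},\dots,a_n)$ for $0\le k\le n$. By \eqref{eq:conserve}, passing from $k-1$ to $k$ changes the dimension by $\langle D_k,b_k\rangle-\langle a_k,D_{k-1}\rangle$. Put
\[
A(a,D)=\langle a,D\rangle-\kappa^\eps(a),\qquad B(a,D)=-\langle D,a\rangle .
\]
Then the stated formula holds with
\[
\ch=\sum_{k}\bigl(A(a_k,D_{k-1})+B(b_k,D_k)+[k\text{ is marked}]\bigr).
\]
The definition of the form gives
\[
\langle a,D\rangle=\sum_{c\in D}\chi_{c-1}(a)-\kappa^\eps(a)\lfloor|D|/2\rfloor-\kappa^{-\eps}(a)\lceil|D|/2\rceil .
\]
Together with \eqref{eq:form}, this yields the following table, where $c$ runs over $D$.
\[
\begin{array}{c|c|c|c}
a&A(a,D)&B(a,D)&\gamma_a\psi_T\ne0\text{ if and only if}\\\hline
j&\#\{c>j\}&\#\{c\ge j\}&j\notin D\\
\bar j&\#\{c\le j\}-1&\#\{c<j\}&j\in D\\
\eps&\lceil|D|/2\rceil-1&\lfloor|D|/2\rfloor&|D|\text{ is odd}\\
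-\eps&\lfloor|D|/2\rfloor&\lceil|D|/2\rceil&|D|\text{ is even}
\end{array}
\]
If $\gamma_a\psi_T\ne0$, then $A=B\ge0$, and both vanish exactly when $a\cdot D$ is defined. If $\gamma_a\psi_T=0$, then $A=B-1$.

An unmarked column with labels $a,b,T,T'$ contributes the inner product of $\gamma_a\psi_T$ and $\gamma_b\psi_{T'}$, so both vectors are nonzero. Its term in $\ch$ is therefore nonnegative, and it is zero exactly for ordinary tiles. Each ordinary tile contributes $+1$, by Lemma \ref{lem:sign}.

The term of a marked column is $2B+1$ if $\gamma_a\psi_T\ne0$, and $2B$ otherwise. By the table, it is zero exactly for marked tiles. Each of these contributes $t_k-y$.
\end{proof}

\begin{lemma}\label{lem:birth}
Suppose that a term of $F_j^\eps$ or of $E^\eps$ takes $\ba$ to $\bb$. Then
\[
\dim\bb=\dim\ba+\sum_k\chi_j(a_k)-\rho-\ch\qquad\text{or}\qquad\dim\bb=\dim\ba+\rho-\ch,
\]
respectively, for an integer $\ch\ge0$. The terms with $\ch=0$ are exactly the births of color $j$, respectively the deaths, of Definition \ref{def:tiling}. All terms have coefficient $+1$.
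\end{lemma}

\begin{proof}
Let $F_j^\eps$ act in column $k_0$. It adds to that letter the vector $\delta=\eps-j=\bar j-(-\eps)$, which satisfies
\[
\langle\delta,b\rangle=(\chi_j-\kappa^\eps)(b),\qquad\langle a,\delta\rangle=(\kappa^{-\eps}-\chi_{j-1})(a).
\]
Since $(\chi_j-\kappa^\eps)(a_{k_0})=1$, the first formula holds with
\[
\ch=\sum_{k>k_0}(\chi_j+\chi_{j-1}-\chi_0)(a_k).
\]
The summand equals $[c\le j]+[c<j]$ on a plain letter $c$, equals $1$ on $\pm$, and equals $[c>j]+[c\ge j]$ on $\bar c$. It vanishes exactly on the letters ignored by a birth of color $j$.

The operator $E^\eps$ subtracts the vector $\delta$ for $j=1$. So the second formula holds with $\ch=\sum_{k<k_0}\chi_1(a_k)$. Here $\chi_1\ge0$ vanishes exactly on the plain letters $c>1$.
\end{proof}

We grade polynomials by their total degree in $t,y,z$.

\begin{prop}\label{prop:lowest}
The polynomial $Z_w$ has no terms of degree less than $d-\ell(w)$, and its part of degree $d-\ell(w)$ is $\sum_{\mathcal T\in\Til(w)}\wt(\mathcal T)$. Every tiling has $d-\ell(w)$ marked tiles.
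\end{prop}

\begin{proof}
We use Lemma \ref{lem:coloring}. The functional $\xi^{\otimes n}\circ\prod_{j\in J(\mathbf c)}G_j$ takes the value $1$ on the words which contain each plain letter $j\in J(\mathbf c)$ once and have all their other letters in $W$. It vanishes on all other words. Consider a configuration of $M_{\mathbf c}$ which goes from $w^{-1}$ to such a word $\mathbf f$ and has $m$ marked columns in all.

For a birth of level $p$ and color $j$, let $N=\sum_k\chi_j(a_k)$, evaluated just before the birth. This sum is initially $j$. It is unchanged by rows and deaths, and it grows by one at each birth of color greater than $j$. The earlier births have levels at most $p$, and their colors greater than $j$ are distinct. So $N\le p$, with equality exactly when all of the colors $j+1,\dots,p$ have already been used. Thus $N=p$ holds for all births if and only if $\mathbf c$ is the coloring of Definition \ref{def:schedule}.

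Adding up Lemmas \ref{lem:row} and \ref{lem:birth} and using \eqref{eq:deg}, we get
\begin{equation}\label{eq:count}
m=d-\ell(w)+\dim\mathbf f+\sum_{\text{births}}(p-N)+\sum_{\text{steps}}\ch .
\end{equation}
The last three terms are nonnegative, by Lemma \ref{lem:sorted} and the above. They all vanish exactly when the configuration is a tiling, and it then contributes $+\wt(\mathcal T)$.

Every tiling arises in this way. Indeed, for $j\ge2$, the number of letters $j$ minus the number of letters $\bar j$ in its last word is $[j\in J(\mathbf c)]$, and a sorted word contains no $\bar j$.
\end{proof}

\subsection{The identity permutation}

\begin{prop}\label{prop:identity}
The part of degree $d$ of $Z_e$ is $\Phi_{P^+}(t)\,\Phi_{P^-}(t)$.
\end{prop}

\begin{proof}
This time we expand $M$ itself, with the operators $G_j$ in their original places.

\emph{Step 1: once $G_2,\dots,G_p$ have acted, and before $G_{p+1}$ acts, the word consists of $p$ letters from $W$ followed by $p+1,\dots,n$.} For $j\ge2$, let $\nu_j(k)$ be the number of letters $j$ minus the number of letters $\bar j$ in the first $k$ columns. A row decreases $\nu_j(k)$ by $[j\in D_k]$. The operator $G_j$ can only decrease it, and the other operators preserve it. Initially $\nu_j(k)=[k\ge j]$, and at the end $\nu_j(k)=0$. Hence $\nu_j(k)=0$ at all times for $k<j$, so color $j$ never occurs to the left of column $j$.

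For $j>p$ we still have $\nu_j(n)=1$, so color $j$ does occur. By downward induction on $j$, column $j$ holds the plain letter $j$ for all $j>p$. The operator $G_{p+1}$ cannot create $\overline{p+1}$ in the first $p$ columns. It must therefore replace $p+1$ by $1$, with coefficient $+1$. After that, $\nu_{p+1}$ is identically zero for good. This proves Step 1. It also follows that, in every row, $D_k\subseteq\{1\}$ for all $k$, and $D_k=\varnothing$ for $k\ge p$.

\emph{Step 2: the degree count.} By \eqref{eq:form}, the replacement made by $G_{p+1}$ does not change the dimension. At a birth of level $p$, Step 1 gives $\sum_k\chi_1(a_k)=p$. As in \eqref{eq:count}, the number of marked columns is therefore $d+\dim\mathbf f+\sum\ch$, where $\mathbf f$ is the last word. So the part of degree $d$ comes from the configurations in which $\mathbf f$ is sorted and every $\ch$ vanishes. They contribute with the sign $+$.

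\emph{Step 3: these configurations are the pairs of runs.} Say that a column holds an $\eps$-particle if its letter is an $\eps$-letter. The letters $1,+,-,\bar1$ then record the four possible occupations by two kinds of particles. A birth of level $p$ and sign $\eps$ creates an $\eps$-particle in column $p$, which must not already hold one. A death of sign $\eps$ removes an $\eps$-particle from column $1$.

Consider a row of sign $\eps$. In the columns to the right of $p$, the tiles are ordinary and forced. For $a\in W$ and $D\subseteq\{1\}$, the set $a\cdot D$ is defined if and only if $|D|=\kappa^\eps(a)$. It then has $1-\kappa^{-\eps}(a)$ elements. So in the first $p$ columns, the ordinary tiles are those with
\[
|D|=\kappa^\eps(a),\qquad|D'|=\kappa^\eps(b),\qquad\kappa^{-\eps}(a)=\kappa^{-\eps}(b).
\]
The marked tiles are those where $a=b$ is an $\eps$-letter and $D=D'=\varnothing$. Thus the $(-\eps)$-particles do not move. Each $\eps$-particle either stays in its column $k$, with weight $t_k-y$, or moves one step to the left across an edge labeled $\{1\}$. Every such move of the $\eps$-particles to distinct columns arises exactly once.

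Finally, $\mathbf f$ is sorted if and only if each kind of particle fills an initial segment of the columns. We have obtained a weight-preserving bijection with the pairs consisting of a run of $P^+$ and a run of $P^-$.
\end{proof}

\section{Schubert Expansion}\label{sec:expansion}

\subsection{Three sets of variables}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take a reduced word $w=s_{i_1}\cdots s_{i_\ell}$. By Proposition \ref{prop:recursion},
\[
Z_w=(s_{i_1}+\partial_{i_1})\cdots(s_{i_\ell}+\partial_{i_\ell})\,Z_e .
\]
Each $s_i$ preserves the degree, and each $\partial_i$ lowers it by one. By Propositions \ref{prop:lowest} and \ref{prop:identity}, the polynomial $Z_e$ equals $\Phi_{P^+}(t)\Phi_{P^-}(t)$ plus terms of degree greater than $d$. Comparing the parts of degree $d-\ell$, and using Proposition \ref{prop:lowest} for $w$, gives
\[
\sum_{\mathcal T\in\Til(w)}\wt(\mathcal T)=\partial_w\bigl(\Phi_{P^+}(t)\,\Phi_{P^-}(t)\bigr).
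\]
By \eqref{eq:extract}, the right side is the required coefficient. The number of marked tiles was found in Proposition \ref{prop:lowest}.
\end{proof}

\subsection{Graham positivity}

\begin{lemma}\label{lem:graham}
Let $u\in S_n$ be vexillary, and suppose that $P^\eps$ begins with $P_u(y)$. Set $y=t$. In a tiling of nonzero weight, the word above the row $\row^\eps(y_l)$ of $P_u(y)$ has no $\eps$-letter in the columns $1,\dots,l$. Hence each marked tile in that row has weight $t_k-t_l$ with $k>l$.
\end{lemma}

\begin{proof}
By \eqref{eq:prefix} and Definition \ref{def:tiling}, the number of $\eps$-letters in the first $k$ columns can decrease only at a death of sign $\eps$. There is no such death within $P_u(y)$.

We use induction on $l$; note that $l\le q_1<n$. The word below the row $\row^\eps(y_l)$ has no $\eps$-letter in the columns $1,\dots,l-1$. This is vacuous for $l=1$. For $l>1$ it follows from the statement for the later row $\row^\eps(y_{l-1})$. By \eqref{eq:prefix}, the word above the row has none there either, and $D_{l-1}=\varnothing$.

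If the letter $a$ above column $l$ were an $\eps$-letter, then $a\cdot\varnothing$ would be undefined. The tile in that column would then be marked, with weight $t_l-t_l=0$. This proves the first assertion. The second follows because marked tiles carry $\eps$-letters.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The levels of $P_u(y)$ and $P_v(z)$ are less than $n$. So \eqref{eq:main} follows from Theorem \ref{thm:general} and Lemma \ref{lem:vex}. Lemma \ref{lem:graham}, applied to both signs, gives the statement about $y=z=t$. If $\ell(w)=\ell(u)+\ell(v)$, then no tiling has a marked tile, and all weights equal $1$.
\end{proof}

\subsection{Application to $321$-avoiding permutations}
Let $u$ be vexillary, and let $r$ be the number of births in $P_u(y)$. Form $\widehat P_u(y)$ by appending to $P_u(y)$ a sequence of $r$ deaths, with a row $\row(y_1)$ between any two consecutive ones. At the end of $P_u(y)$, the $i$-th particle is at a site $k\ge i$. It must reach site $1$ in $i-1$ further rows. So $k=i$, and it moves in each of these rows. Hence $\Phi_{\widehat P_u(y)}=\Sch_u(x;y)$.

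\begin{theorem}\label{thm:mixed}
Let $u,v,w\in S_n$, where $u$ is vexillary and $v=v_{\alpha,\beta}$ is $321$-avoiding, with $\alpha,\beta\subseteq[n]$. Take a schedule of $P^+=\widehat P_u(y)$ and $P^-=\bir(\alpha_1),\dots,\bir(\alpha_h)$, and set $y=t$. In Definition \ref{def:tiling}, replace the condition on the last word by the following one: it has $-$ in the columns $\beta_1,\dots,\beta_h$, and weakly increasing plain letters elsewhere.

Then $c_{u,v}^w(t)$ is the sum of the weights of these tilings. Each weight is zero or a product of positive roots.
\end{theorem}

\begin{proof}
Extend the schedule by the remaining instructions of $P_{\alpha,\beta}(z)$, which we call the \emph{tail}. By Theorem \ref{thm:general} and Lemma \ref{lem:321}, the tilings for the extended schedule compute $c_{u,v}^w(t;y,z)$. Let $\ba$ be the word just before the tail. We compute the total weight $Y(\ba)$ of the ways to complete the tiling from $\ba$.

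During the tail, the population of $P^+$ is zero. So all letters are plain or $-$, and $|D_k|\le1$ in each row by \eqref{eq:prefix}. The possible tiles $(D,a,b,D')$ are the marked tile $(\varnothing,-,-,\varnothing)$, the ordinary tiles
\[
(\varnothing,c,c,\varnothing),\qquad(\varnothing,c,-,\{c\}),\qquad(\{c\},-,-,\{c\}),\qquad(\{c\},-,c,\varnothing),
\]
and the ordinary tiles $(\{c\},j,j,\{c\})$ with $j>c$.

Consider the inversions of the subword of plain letters. A tile of the last kind creates an inversion, and the other tiles preserve the subword. A death creates an inversion unless it occurs in column $1$, and it destroys none. The last word has no inversions. So $Y(\ba)=0$ unless the plain letters of $\ba$ weakly increase. If they do, then the completions are exactly the ways of moving the letters $-$ as particles in a run.

Let $\alpha'$ be the set of columns of the letters $-$ in $\ba$. If $\alpha_i'>\beta_i$ for some $i$, there is no such run. Otherwise Lemma \ref{lem:321} gives $Y(\ba)=\Sch_{v_{\alpha',\beta}}(t;z)$, which at $z=t$ equals $[\alpha'=\beta]$. This proves the formula.

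For the rows of $P_u(y)$, positivity follows from Lemma \ref{lem:graham}, whose proof does not involve the last word. In the appended rows, the weights are $t_k-t_1$.
\end{proof}

\subsection{Further consequences}
The first consequence uses descent cycling \cite{Kn}. If $u(i)>u(i+1)$ and $v(i)<v(i+1)$, then $\Sch_{us_i}\Sch_v=\partial_i(\Sch_u\Sch_v)$. Hence
\begin{equation}\label{eq:cycling}
c_{us_i,v}^w=\begin{cases}c_{u,v}^{ws_i},&w(i)<w(i+1),\\0,&\text{otherwise}.\end{cases}
\end{equation}

\begin{coro}\label{cor:cycling}
The Main Theorem gives a Graham-positive rule for every pair obtained from a pair of vexillary permutations by the moves $(u,v)\mapsto(us_i,v)$ of \eqref{eq:cycling} and by exchanging $u$ and $v$. All pairs with separated descents are obtained in this way.
\end{coro}

\begin{proof}
The first assertion follows from \eqref{eq:cycling}. For the second, suppose that the descents of $u\in S_n$ are at most $k$, and that those of $v\in S_n$ are at least $k$. Reversing moves with $i<k$, we make $u$ decreasing on $[k]$. Reversing moves with $i>k$, we then make $v$ decreasing on $\{k+1,\dots,n\}$. Now $u$ is decreasing on the first $k$ positions and increasing on the rest, and $v$ is increasing on the first $k$ positions and decreasing on the rest. Both avoid $2143$.
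\end{proof}

\begin{coro}\label{cor:symmetry}
Let $u,v,w\in S_n$ with $\ell(w)=\ell(u)+\ell(v)$. Suppose that two of $u,v,w_0w$ each avoid $2143$ or $321$. Then $c_{u,v}^w(0)$ is a number of tilings as in Theorem \ref{thm:general}. In particular, these structure constants form a function in $\#\mathsf P$.
\end{coro}

\begin{proof}
The integer $c_{u,v}^w(0)$ is the intersection number of the Schubert classes of $u$, $v$ and $w_0w$. It is symmetric in these three permutations, so Theorem \ref{thm:general} applies by Lemmas \ref{lem:vex} and \ref{lem:321}. A tiling has $n$ columns and $O(n)$ steps, and it can be checked in polynomial time.
\end{proof}

\appendix

\section{The Yang--Baxter Equation}\label{sec:YBE}

We prove Proposition \ref{prop:YBE}. Put $g_{ab}=(e_a,e_b)$, $g^{ab}=(e^a,e^b)$ and $\Gamma_i=L_i(0)$. We describe operators on $V\otimes V\otimes\Lambda$ by their entries from $e_{a_1}\otimes e_{a_2}$ to $e_{b_1}\otimes e_{b_2}$. For example, $Q$ has entries $g^{b_1b_2}g_{a_1a_2}$. Define $H$, $X$ and $Y$ by the entries
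\[
H=\gamma^{b_2}\gamma^{b_1}\gamma_{a_2}\gamma_{a_1},\qquad X=g^{b_1b_2}\gamma_{a_2}\gamma_{a_1},\qquad Y=\gamma^{b_2}\gamma^{b_1}g_{a_1a_2}.
\]
The Clifford relations and the identity $\sum_c\gamma^c\gamma_c=n+1$ give
\begin{gather*}
\Gamma_2\Gamma_1=\Pi\Gamma_1-H,\qquad\Pi\Gamma_1=\Gamma_2\Pi,\\
(\Pi+1)H=X,\qquad H(\Pi+1)=Y,\qquad QH=(n+1)X,\qquad HQ=(n+1)Y,\\
Q\Gamma_1=X,\qquad Q\Gamma_2=Q-X,\qquad\Gamma_2Q=Y,\qquad\Gamma_1Q=Q-Y.
\end{gather*}
Hence $\Gamma_1+\Gamma_2$ commutes with $\Pi$ and $Q$. Using $Q\Pi=\Pi Q=Q$, we also obtain
\[
[\Pi,\Gamma_2\Gamma_1]=\Gamma_1-\Gamma_2-(X-Y),\qquad[Q,\Gamma_2\Gamma_1]=-n(X-Y),\qquad Q\Gamma_2-\Gamma_1Q=-(X-Y).
\]
Put $\zeta=\zeta_1-\zeta_2$, and write $\check R=1+\zeta\Pi+\omega Q$ with $\omega=-\zeta/(\zeta+n)$. The difference of the two sides of the required equation is
\[
[\check R,\Gamma_2\Gamma_1]+\zeta\,(\check R\,\Gamma_2-\Gamma_1\check R)=-\bigl(\zeta+\omega n+\omega\zeta\bigr)(X-Y)=0.\qed
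\]

\end{document}
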